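\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Hb}{\mathbb H}
\newcommand{\Ac}{\mathcal A}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Fb}{\mathbf F}
\newcommand{\ve}{\varepsilon}
\newcommand{\DOA}{(\partial\Omega)_\alpha}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\qh}{qh}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Ext}{Ext}

\begin{document}
\centerline{\large\bf A trace theorem for Sobolev $W^1_p$-functions}
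\centerline{\large\bf with an absolute constant}
\bigskip
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
\begin{abstract}
For $1\le p<\infty$ and any domain $\Omega\subset\R^n$, the trace norm of $W^1_p(\Omega)$ is equivalent to a double integral over the boundary, with a constant independent of $\Omega$, $p$ and $n$. For $p>1$ the finiteness of this integral characterizes the traces among quasi-continuous functions. Linear extension operators cannot achieve such a constant.
\end{abstract}

\section{Introduction}

{\bf 1.1. The trace problem and its constants.}
Let $\Omega\subset\R^n$ be a domain and let $1\le p<\infty$. By $X$ we mean either $W^1_p(\Omega)$ or its homogeneous version $L^1_p(\Omega)$, with
$$
\|F\|_X^p=\int_\Omega(|\nabla F|^p+\ve|F|^p)\,dx .
$$
Here $\ve=1$ in the first case, $\ve=0$ in the second, and $|\cdot|$ is the Euclidean norm. The boundary values of functions from $X$ form the space $\tr X$, and $\|f\|_{\tr X}$ is the infimum of $\|F\|_X$ over all extensions $F$ of $f$.

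\begin{problem}
Describe $\tr X$, and compute $\|f\|_{\tr X}$ from the values of $f$ up to a factor which depends on none of $\Omega$, $p$, $n$.
\end{problem}

For $L^1_2$ there is an exact answer: the formula of Douglas \cite{Dg}, extended to general domains by Doob \cite{Db}. For other $p$, traces have been described for many classes of domains and sets; see Gagliardo \cite{Ga}, Jonsson and Wallin \cite{JW}, Maz'ya and Poborchi \cite{MP}, and Tyulenev and Vodop'yanov \cite{TV}. Tyulenev \cite{T} treats arbitrary compact sets for $p\le n$, with a small loss in the exponent. On weighted trees, Yang, Yuan and Zhao \cite[Proposition 2.3]{YYZ} obtain a two-point trace formula with constants depending on $p$.

Our starting point is the theorem of Shvartsman \cite{S}, which covers every domain $\Omega\ne\R^n$ when $p>n$. Put $\alpha=(p-n)/(p-1)$ and $\delta=\dist(\cdot,\partial\Omega)$. Let $\DOA$ be the set of points added by completing $\Omega$ in the metric $|x-y|^\alpha+\inf_\gamma\int_\gamma\delta^{\alpha-1}ds$, where $\gamma$ joins $x$ to $y$ in $\Omega$. Each $F\in X$ has continuous boundary values $\tr_\alpha F$ on $\DOA$. For a Whitney cube $Q$, the segment from its center to a boundary point nearest to $Q$ ends at a point $\omega_Q\in\DOA$. Set
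\begin{equation}\label{V}
V(f)=\sum_{Q\cap Q'\ne\emptyset}\frac{|f(\omega_Q)-f(\omega_{Q'})|^p}{(\diam Q)^{p-n}}
+\ve\sum_{\diam Q\le1}|Q|\,|f(\omega_Q)|^p .
\end{equation}
Then $f$ is a trace if and only if it is continuous and $V(f)<\infty$. Moreover, $V(f)^{1/p}$ is equivalent to the trace norm, with constants depending on $n$ and $p$. See Theorems 5.1 and 5.3 of \cite{S}, their proofs, and Remark 1.10 there.

These constants do degenerate. If $\Omega$ is the plane without two points and $f$ takes the values $0$ and $1$ there, then $\|f\|_{\tr L^1_p}\to0$ as $p\downarrow2$, while $V(f)$ stays away from zero.

\medskip
{\bf 1.2. The Sobolev boundary for an arbitrary exponent.}
Fix a closed cube $Q_0\subset\Omega$. Topological notions in $X$ refer to the complete norm $\|F\|_*=\|F\|_X+\|F\|_{L_p(Q_0)}$.

Let $\Omega^*$ be a compact metrizable space containing $\Omega$ as an open subset, and let $\Gamma=\Omega^*\setminus\Omega$. If $\ve=1$, we mark a point $\dagger\in\Gamma$, possibly isolated, at which all functions on $\Gamma$ or $\Omega^*$ are required to vanish. Let $\Ac$ be the set of continuous functions on $\Omega^*$ whose restrictions to $\Omega$ are locally Lipschitz and belong to $X$.

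\begin{definition}
$\Gamma$ is a \emph{Sobolev boundary} of $\Omega$ if $\Omega$ is dense in $\Omega^*\setminus\{\dagger\}$, and $\Ac$ separates the points of $\Omega^*$ and is dense in $X$.
\end{definition}

For a bounded Lipschitz domain one can take $\partial\Omega$, with $\dagger$ added if $\ve=1$. In general, take a dense sequence of bounded smooth functions in $X$ which includes a bump function for each rational ball compactly contained in $\Omega$. It embeds $\Omega$ into $\R^{\mathbf N}$. The closure of the image, together with $\dagger=0$ if $\ve=1$, serves as $\Omega^*$. From now on $\Gamma$ is any Sobolev boundary.

We define traces by functional completion, as in \cite{AS}. Let $\Pc$ be the set of sums $h=\sum h_i$ with $0\le h_i\in\Ac$ and $\sum\|h_i\|_*<\infty$. A set is \emph{polar} if some $h\in\Pc$ is infinite on it, and ``q.e.'' means outside a polar set. Functions which agree q.e.\ are identified. A function $f:\Gamma\to\R$ is \emph{quasi-continuous} if, for some $h\in\Pc$, its restriction to each compact set $\Gamma\cap\{h\le M\}$ is continuous.

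Given $F\in X$, choose $F_i\in\Ac$ with $\|F-F_i\|_*\le4^{-i}$. Then $h=\sum2^i|F_{i+1}-F_i|\in\Pc$, and $F_i$ converges uniformly on each set $\{h\le M\}$. The limit on $\Gamma$ is the \emph{trace} $\tr F$. It is quasi-continuous and does not depend on the choice of $F_i$.

We show in Lemma \ref{basic} that the kernel $X_0$ of $\tr$ is the closure of $C_c^\infty(\Omega)$. So $\tr X=X/X_0$ does not depend on $\Gamma$. For $p>n$ it is isometric to the trace space of \cite{S}; see Section 6.

\medskip
{\bf 1.3. Main results: a trace criterion with an absolute constant, and the cost of linearity.}
For a measure $J$ on $\Gamma\times\Gamma$ we write
$$
[f]_J=\Big(\iint|f(\xi)-f(\eta)|^p\,dJ(\xi,\eta)\Big)^{1/p}.
$$
When $\ve=1$, the pairs $(\xi,\dagger)$ contribute a weighted $L_p$-norm of $f$.

\begin{theorem}\label{main}
There is an absolute constant $C$ with the following property. For every $n$, every $p\in[1,\infty)$, every domain $\Omega\subset\R^n$ and either choice of $X$, there is a Borel measure $J$ on $\Gamma\times\Gamma$, whose marginals vanish on polar sets, such that
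\begin{equation}\label{eq}
\|f\|_{\tr X}\le[f]_J\le C\|f\|_{\tr X}\qquad\text{for all } f\in\tr X .
\end{equation}
If $p>1$, then a function $f:\Gamma\to\R$ belongs to $\tr X$ if and only if it is quasi-continuous and $[f]_J<\infty$.
\end{theorem}

In the range of \cite{S} the criterion can be stated on $\DOA$, using only the points which occur in \eqref{V}.

\begin{theorem}\label{discrete}
Let $n<p<\infty$ and $\Omega\ne\R^n$. There are weights $c_{Q,Q'}\ge0$ and $c_Q\ge0$, indexed by Whitney cubes, such that $f:\DOA\to\R$ is the trace of a function from $X$ if and only if $f$ is continuous and
$$
\lambda(f)=\sum_{Q,Q'}c_{Q,Q'}|f(\omega_Q)-f(\omega_{Q'})|^p+\ve\sum_Qc_Q|f(\omega_Q)|^p<\infty .
$$
Moreover, $\|f\|_{\tr X}\le\lambda(f)^{1/p}\le C\|f\|_{\tr X}$ with an absolute constant $C$.
\end{theorem}

The extension in \cite{S} is the linear Whitney operator. The last result shows that the two theorems above need a nonlinear one. Throughout the paper $p'=p/(p-1)$ and
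$$
r=\min\{n,\max(p,p')\}.
$$

\begin{theorem}\label{linear}
Let $1<p<\infty$. There are absolute constants $C,c>0$ such that:

(i) For every $\Omega$ there is a linear operator $\Ext:\tr X\to X$ with $\tr\Ext f=f$ and norm at most $Cr^{1/2}$.

(ii) For some $\Omega\subset\R^n$, every linear extension operator for $L^1_p(\Omega)$ has norm at least $cr^{1/4}$.
\end{theorem}

\begin{remark}
The measure $J$ and the weights come from a separation argument, and we have no closed formula for them like \eqref{V}. Such a formula would give the $p$-capacity of an arbitrary condenser within the factor $C^p$. For $p=1$ we prove \eqref{eq} but not the membership criterion. We also do not find the exact order in Theorem \ref{linear}. The exponents $1/4$ and $1/2$ are those of the bounds for Lipschitz extension from subsets of Euclidean space into Banach spaces recorded in \cite{N}.
\end{remark}

The proof first treats finitely many functions, viewed as one mapping into $\ell_p$. We extend their traces by a nearest-point rule in the target and smooth the result at a suitable random scale (Sections 3 and 4). A minimax argument then gives one measure for all functions (Section 5).

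This use of duality comes from the theory of vertex sparsifiers; see Moitra \cite{Mo} and K.~and Y.~Makarychev \cite{MM}. Random partitions were brought into extension theory by Lee and Naor \cite{LN}. Thresholding a smoothed indicator to avoid a dimensional loss is an idea from surface area testing \cite{KNOW}. The main new step is the choice of scale in Proposition \ref{scale}, which loses nothing as $p\to1$, $p\to\infty$ or $n\to\infty$.

\section{Traces and polar sets}

The letters $C,c$ denote positive absolute constants, which may vary from line to line. Any other dependence is displayed. By the Stone--Weierstrass theorem, $\Ac$ is uniformly dense in $C(\Omega^*)$.

\begin{lemma}\label{basic}
(i) If $F_i\to F$ in $X$, then $\tr F_i\to\tr F$ q.e.\ along a subsequence.

(ii) $\tr\min(F,a)=\min(\tr F,a)$ for every constant $a\ge0$. In particular, $\tr$ preserves inequalities.

(iii) $X_0=\ker\tr$ is the closure of $C_c^\infty(\Omega)$.
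\end{lemma}

\begin{proof}
Write $F\in X$ as a rapidly convergent series in $\Ac$. This gives $|\tr F|\le\sum h_i$ q.e., with $0\le h_i\in\Ac$ and $\sum\|h_i\|_*\le2\|F\|_*$. So $\sum\|F_i-F\|_*<\infty$ implies $\sum|\tr F_i-\tr F|<\infty$ q.e., which proves (i). Part (ii) follows, since $F\mapsto\min(F,a)$ is continuous in $X$ and preserves $\Ac$.

By (i), $X_0$ is closed, and it contains $C_c^\infty(\Omega)$. Conversely, let $F\in X_0$. By (ii) we may assume $0\le F\le1$. There is $h\in\Pc$ such that a representative of $F$ is continuous on each set $\{h\le M\}\subset\Omega^*$ and vanishes on $\Gamma\cap\{h<\infty\}$. Then $(F-(1+h)/M)_+$ vanishes outside the compact set $\{h\le M,\ F\ge1/M\}\subset\Omega$, and tends to $F$ in $X$ as $M\to\infty$. It remains to mollify.
\end{proof}

\begin{lemma}\label{polar}
Suppose that $J$ vanishes on the diagonal and $[\tr F]_J\le C\|F\|_X$ for all $F\in\Ac$. Then the marginals of $J$ vanish on polar sets, and the inequality holds for all $F\in X$.
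\end{lemma}

\begin{proof}
Let $h=\sum h_i\in\Pc$, $E=\Gamma\cap\{h=\infty\}$ and $F\in\Ac$. As $k\to\infty$ and then $M\to\infty$, the functions $F\min(1,M^{-1}\sum_{i\le k}h_i)\in\Ac$ tend to $F1_E$ on $\Gamma$, and their norms tend to $0$. By Fatou's lemma, $[F1_E]_J=0$. Let $F$ run over a countable uniformly dense set. We find that $J$-almost no pair $\xi\ne\eta$ has a point in $E$. The second assertion now follows from Fatou's lemma.
\end{proof}

\section{Random scales adapted to a Sobolev mapping}

Let $\|\cdot\|$ be the $\ell_p$-norm and let $\Hb=\{(u_0,\dots,u_N)\in\R^{N+1}:u_0>0\}$. In this section and the next, $G=(G_0,\dots,G_N):\Omega\to\Hb$ is locally Lipschitz and \emph{proper}, that is, preimages of compact sets are compact. We put
$$
w=G_0,\qquad g=\Big(\sum_j|\nabla G_j|^p\Big)^{1/p},
$$
and assume that $g\in L_p(\Omega)$.

Let $Z$ and $Z_k$, $k\in\Z$, be independent standard Gaussian vectors in $\R^n$. The symbols $\E$, $\Pb$ and $\|\cdot\|_q$ refer to these vectors. If $\gamma_q\le\sqrt q$ is the $L_q$-norm of a standard normal variable, then a.e.
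\begin{equation}\label{gauss}
\|\partial_zG\|\le|z|\,g,\qquad \E\|\partial_ZG\|^p=\gamma_p^p\,g^p .
\end{equation}

Let $\qh$ be the distance in $\Hb$ with length element $\|du\|/u_0$. It satisfies the standard estimates
\begin{equation}\label{qh}
\log\Big(1+\frac{\|u-v\|}{u_0}\Big)\le\qh(u,v)\le\frac{\|u-v\|}{\min(u_0,v_0)} .
\end{equation}
Put $d(x,y)=\min\{1,\qh(G(x),G(y))/20\}$ for $x,y\in\Omega$, and $d(x,y)=1$ for all other $x,y\in\R^n$. Then $d$ satisfies the triangle inequality, and $|\nabla_xd(x,y)|\le g(x)/w(x)$ a.e.\ in $\Omega$. By \eqref{qh}, the set $U_x=\{y:d(x,y)<1\}$ is relatively compact in $\Omega$, and
\begin{equation}\label{U}
\|G(y)-G(x)\|\le Cw(x),\qquad y\in U_x .
\end{equation}

Finally, put $m=1$ if $p<2$ and $m=\min(p,2n)$ if $p\ge2$. For $x\in\Omega$ let
$$
\ell_k=4^k,\qquad y_k=x+\ell_kZ_k/\sqrt m .
$$

\begin{lemma}\label{entropy}
Let $\phi:\R^n\times\R^n\to[0,1]$ be Borel and not a.e.\ zero, and let $q\ge m/2$. Put $b(x)=\|\phi(y_k,y_{k+1})\|_q$ and $b^*(x)=\|\phi(y_k,y_{k+1})\|_{2q}$. Then $b$ is smooth and positive, and
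$$
|\nabla b|\le4\ell_k^{-1}\,b\sqrt{\log(b^*/b)}\le4\ell_k^{-1}.
$$
\end{lemma}

\begin{proof}
Let $|z|=1$ and $\rho=\phi(y_k,y_{k+1})^q/b^q$. Differentiating the Gaussian densities gives $q\,\partial_zb/b=\E\rho Y$, where $Y$ is a centered Gaussian variable of variance at most $2m/\ell_k^2$. For $t>0$, Jensen's inequality gives
$$
t\,\E\rho Y\le\E\rho\log\rho+\log\E e^{tY}\le\log\E\rho^2+t^2m/\ell_k^2 .
$$
Since $\log\E\rho^2=2q\log(b^*/b)$, it remains to optimize in $t$.
\end{proof}

\begin{proposition}\label{scale}
There is a function $H\ge g/w$ with $\|wH\|_{L_p}\le C\|g\|_{L_p}$ and, for each $s\in\{1,m\}$, there are functions $0\le\psi_k\in W^1_{1,loc}(\Omega)$, $k\in\Z$, such that a.e.
\begin{gather}
\sum_k\psi_k^s\le1,\qquad\sum_k\psi_k^s\,\E(1-d(x,y_k))^s\ge c_0^s,\qquad c_0=1/128,\label{a}\\
\Big(\sum_k|\nabla\psi_k|^s\Big)^{1/s}+\sum_k\psi_k/\ell_k\le CH .\label{b}
\end{gather}
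\end{proposition}

\begin{proof}[Proof for $p\ge2$]
\emph{Step 1: the function $H$.} Put
$$
H_0(x)=\sup_k\ell_k^{-1}\|d(x,y_k)\|_m,\qquad H=H_0+g/w .
$$
The function $H_0$ is positive and locally bounded. Extend $\partial_zG$ by zero outside $\Omega$, and let
$$
M_z(x)=\sup_{t>0}\frac1t\int_0^t\|\partial_zG(x+\tau z)\|\,d\tau .
$$
We claim that $d(x,x+tz)\le2tM_z(x)/w(x)$. We may assume $tM_z(x)\le w(x)/2$. As long as the segment from $x$ to $x+tz$ stays in $\Omega$, its image stays within distance $w(x)/2$ of $G(x)$. By properness the whole segment lies in $\Omega$. On it $w\ge w(x)/2$, and the claim follows.

Thus $wH_0\le2m^{-1/2}\|M_Z\|_m$. The one-sided maximal operator on the line has norm $p'\le2$ in $L_p$. Since $m\le p$, Minkowski's inequality gives
$$
\|wH_0\|_{L_p}\le4m^{-1/2}\big(\E\|\partial_ZG\|_{L_p}^m\big)^{1/m}\le C\|g\|_{L_p}.
$$
In the last step we used \eqref{gauss}, with $\gamma_p\le\sqrt p$ if $m=p$, and with $\E|Z|^{2n}\le(3n)^n$ if $m=2n$.

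\emph{Step 2: the accumulated oscillation.} Put
$$
b_i=\|d(y_i,y_{i+1})\|_{m/2},\qquad\beta_j=\max_{i\ge j}2^{j-i}b_i,\qquad\Sigma_k=\sum_{j<k}\beta_j .
$$
We have $0<b_i\le\|d(y_i,y_{i+1})\|_m\le\min(1,5\ell_iH_0)$. Hence $\beta_j\le(5\ell_jH_0)^{1/2}$, and $\beta_j$ is locally a maximum of finitely many smooth functions. Furthermore,
\begin{equation}\label{Sigma}
\E d(x,y_k)\le\Sigma_k\le(5\ell_kH_0)^{1/2},\qquad\Sigma_{k+1}\le2\Sigma_k .
\end{equation}
The first inequality follows from the triangle inequality along $y_k,y_{k-1},\dots$. The last follows from $\beta_j\ge2^{j-k}\beta_k$ for $j<k$. As $U_x$ is bounded, $\lim_{k\to\infty}\Sigma_k\ge1$.

Call $i$ a \emph{record} at $x$ if $\beta_i(x)=b_i(x)$. At a.e.\ $x$, every $j$ has a record $i\ge j$ with $\beta_j=2^{j-i}b_i$ and $\nabla\beta_j=2^{j-i}\nabla b_i$. Put $t_i=b_i/(5\ell_iH_0)\le1$. By Lemma \ref{entropy},
$$
|\nabla b_i|\le20H_0\,t_i\sqrt{\log(1/t_i)}\le20H_0\sqrt{t_i}.
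$$
If $i$ is a record and $i'>i$, then $b_{i'}\le2^{i'-i}b_i$, so $t_{i'}\le2^{i-i'}t_i$. The sum of $\sqrt{t_i}$ over all records is therefore at most $4$. Hence $\Sigma_k$ is locally Lipschitz and
\begin{equation}\label{dSigma}
|\nabla\Sigma_k|\le\sum_j|\nabla\beta_j|\le160H_0 .
\end{equation}
The same lemma gives $|\nabla\log\beta_k|\le4\ell_k^{-1}\sqrt{\log(1/\beta_k)}$, and so
\begin{equation}\label{dbeta}
|\nabla\beta_k^{1/s}|\le4/\ell_k .
\end{equation}

\emph{Step 3: the weights.} Fix a smooth $\zeta:\R\to[0,1]$ equal to $1$ on $[1/16,1/4]$ and supported in $(1/32,1/2)$. Put $\psi_k=\beta_k^{1/s}\zeta(\Sigma_k)$. Only indices with $1/32<\Sigma_k<1/2$ contribute. For these, \eqref{Sigma} gives
$$
\sum\beta_k\le1,\qquad\sum\ell_k^{-1}\le CH_0,\qquad\E(1-d(x,y_k))^s\ge2^{-s}.
$$
Since $\Sigma_{k+1}\le2\Sigma_k$, the sum of $\beta_k$ over the indices with $\zeta(\Sigma_k)=1$ is at least $1/8$. This proves \eqref{a}. By \eqref{dSigma} and \eqref{dbeta}, $|\nabla\psi_k|\le4/\ell_k+C\beta_k^{1/s}H_0$, and \eqref{b} follows.
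\end{proof}

As $p\to1$ the maximal theorem used in Step 1 degenerates. We replace it with a random partition of $\Hb$.

\begin{proof}[Proof for $1\le p<2$]
Here $m=s=1$.

\emph{Step 1: the partition.} Since $\ell_p$ embeds isometrically into $L_1$, there is a finite measure $\mu$ on the unit sphere of $\R^{N+1}$ with $\|v\|=\int|\langle v,\vartheta\rangle|\,d\mu(\vartheta)$. Let $\Theta$ be uniform on $[0,1]$, and divide $\Hb$ into the slabs $\{i<\log u_0+\Theta<i+1\}$, $i\in\Z$. Cut the $i$-th slab by an independent Poisson family of hyperplanes $\{\langle u,\vartheta\rangle=t\}$ with intensity $e^{-i}d\mu\,dt$. We obtain open \emph{cells}, separated by a locally finite family of \emph{walls}. Let $\E'$ and $\Pb'$ refer to this partition.

In the $i$-th slab $e^{i-1}<u_0<e^{i+1}$, and two of its points $u,v$ remain together with probability $\exp(-e^{-i}\|u-v\|)$. By \eqref{qh},
\begin{equation}\label{sep}
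\Pb'(u,v\text{ lie in one cell})\le\exp(-\qh(u,v)/e).
\end{equation}
For a locally Lipschitz curve $u(t)$ in $\Hb$ and a Borel function $\phi\ge0$, the one-dimensional area formula gives
\begin{equation}\label{cross}
\E'\sum_{t:\ u(t)\text{ lies on a wall}}\phi(t)\le(1+e)\int\phi(t)\frac{\|u'(t)\|}{u_0(t)}\,dt .
\end{equation}

\emph{Step 2: the function $H$.} Let $A(x)$ be the preimage under $G$ of the cell containing $G(x)$. Let $\lambda(x,z)$ be the length of the component of $\{t:x+tz\in A(x)\}$ containing $0$. Put
$$
\rho(x)=\E[1/\lambda(x,Z)],\qquad H=\E'\rho+g/w .
$$
Fix a line $x_0+tz$ and regard all functions as functions of $t$. Almost surely the walls split its intersection with $\Omega$ into intervals $I$, on which $\lambda=|I|$. By \eqref{sep} and properness, almost surely each $I$ is bounded, and its right endpoint $t_I$ lies in $\Omega$ and is mapped to a wall.

Let $0\le\phi\in L_{p'}(\R)$ and $M\phi(t)=\sup_{\tau>0}\tau^{-1}\int_{t-\tau}^t\phi$. Since $w\le e\,w(t_I)$ on $I$, \eqref{cross} yields
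$$
\E'\int\frac{\phi\,w}{\lambda}\,dt\le e\,\E'\sum_Iw(t_I)M\phi(t_I)\le C\int M\phi\,\|\partial_zG\|\,dt .
$$
The norm of $M$ in $L_{p'}$ is $p\le2$. By duality and Fubini's theorem,
$$
\|w\,\E'[1/\lambda(\cdot,z)]\|_{L_p}\le C\|\partial_zG\|_{L_p}.
$$
Averaging over $z=Z$ and using \eqref{gauss}, we get $\|wH\|_{L_p}\le C\|g\|_{L_p}$.

\emph{Step 3: the weights.} Fix a smooth $\zeta:[0,1]\to[0,1]$ equal to $0$ on $[0,1/8]$ and to $1$ on $[1/4,1]$. For an open set $A$ and $x\in A$ put
$$
\zeta^A_j(x)=\zeta(\Pb(y_j\in A)),\qquad\psi_k^A=(1-\zeta^A_{k+1})\prod_{j\le k}\zeta^A_j .
$$
Locally in $A$, all but finitely many factors equal $1$. Also $\sum_k\psi^A_k\le1$ and $|\nabla\zeta_j^A|\le C/\ell_j$. Define $\psi_k(x)=\E'\psi_k^{A(x)}(x)$.

Let $A=A(x)$ and suppose that $\ell_j\rho(x)\le1/4$. By Markov's inequality, $\lambda(x,Z)>2\ell_j$ with probability at least $1/2$. In that event one of the points $x\pm\ell_jZ$ lies in $A$. So $\Pb(y_j\in A)\ge1/4$, whence $\zeta_j^A(x)=1$ and $\nabla\zeta_j^A(x)=0$. It follows that, at $x$,
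\begin{equation}\label{cell}
\sum_k\psi_k^A/\ell_k\le16\rho,\qquad\sum_k|\nabla\psi_k^A|\le2\sum_j|\nabla\zeta_j^A|\le C\rho .
\end{equation}

Let $[x,x+z]\subset\Omega$. The set $A(\cdot)$ is constant on this segment unless its image meets a wall. By \eqref{cross},
$$
\sum_k|\psi_k(x+z)-\psi_k(x)|\le\int_0^1\Big(\frac{8\|\partial_zG\|}{w}+\E'\sum_k|\partial_z\psi_k^A|\Big)(x+tz)\,dt,
$$
where $A=A(x+tz)$. The integrand is at most $C|z|H$, and $H$ is locally integrable. Hence $\psi_k\in W^1_{1,loc}$, and for each $z$ the sum $\sum_k|\partial_z\psi_k|$ is a.e.\ bounded by the integrand. Put $z=Z$ and average, using $\E|\langle Z,v\rangle|=\gamma_1|v|$. With \eqref{gauss} and \eqref{cell} this gives \eqref{b}.

It remains to prove the lower bound in \eqref{a}. The probability $\Pb(d(x,y_k)<1/2)$ tends to $1$ as $k\to-\infty$ and to $0$ as $k\to\infty$. Let $k^*$ be the least $k$ for which it is below $1/32$. Since $\exp(-10/e)<1/32$, \eqref{sep} gives $\E'\Pb(y_{k^*}\in A(x))\le1/16$. So with $\Pb'$-probability at least $1/2$ we have $\zeta_{k^*}^{A(x)}(x)=0$, and then $\sum_{k<k^*}\psi_k^{A(x)}(x)=1$. Thus $\sum_{k<k^*}\psi_k\ge1/2$, while $\E(1-d(x,y_k))\ge1/64$ for $k<k^*$.
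\end{proof}

\section{Two smoothing operators}

\begin{proposition}\label{smooth}
There are measures $\kappa_x$ on $U_x$, of mass at most $C$ and measurable in $x$, and operators $S,L$ from bounded Borel functions on $\Omega$ to $W^1_{1,loc}(\Omega)$, with the following properties. The operator $L$ is linear, and $Su$ and $Lu$ lie between $\inf u$ and $\sup u$. For a.e.\ $x$ and all $a\in\R$,
\begin{align}
|Su(x)-a|+|Lu(x)-a|&\le C\|u-a\|_{L_p(\kappa_x)},\label{s0}\\
|\nabla Su(x)|+r^{-1/2}|\nabla Lu(x)|&\le CH(x)\|u-a\|_{L_p(\kappa_x)} .\label{s1}
\end{align}
\end{proposition}

\begin{proof}
For $s\in\{1,m\}$, take the corresponding weights from Proposition \ref{scale} and put
$$
\mu_x^s(A)=\sum_k\psi_k(x)^s\,\E\big[(1-d(x,y_k))^s1_A(y_k)\big].
$$
This measure lives on $U_x$, and its mass lies in $[c_0^s,1]$. The measure $\kappa_x$ defined below dominates $\mu_x^1+\mu_x^m$.

\emph{The operator $S$.} Take $s=m$. For a Borel set $A$ let $a_k(x)=\|(1-d(x,y_k))1_A(y_k)\|_m$. We vary separately the first argument of $d$ and the center of the Gaussian. By Lemma \ref{entropy} this gives $|\nabla a_k|\le g/w+4/\ell_k$. The function $v_A(x)=\mu_x^m(A)^{1/m}$ is the $\ell_m$-norm of the sequence $(\psi_ka_k)$. So \eqref{a} and \eqref{b} give $v_A\in W^1_{1,loc}$ and $|\nabla v_A|\le CH$.

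Fix a smooth $\Phi:[0,1]\to[0,1]$ equal to $0$ on $[0,c_0/4]$ and to $1$ on $[c_0/2,1]$. Define
$$
Su(x)=\int_{\R}\big(\Phi(v_{\{u>t\}}(x))-1_{\{t<0\}}\big)\,dt .
$$
Clearly $\inf u\le Su\le\sup u$. Let $R=(4/c_0)\|u-a\|_{L_p(\mu_x^m)}$. Since $m\le p$, Chebyshev's inequality gives $\mu_x^m(|u-a|>R)\le(c_0/4)^m$. Hence $v_{\{u>t\}}(x)\le c_0/4$ for $t>a+R$, and $v_{\{u>t\}}(x)\ge c_0/2$ for $t<a-R$. Thus $|Su(x)-a|\le R$. When we differentiate under the integral, only $|t-a|\le R$ contributes, so $|\nabla Su(x)|\le CH(x)R$.

\emph{The operator $L$.} Take $s=1$. Put $I_u(x)=\int u\,d\mu_x^1$ and $Lu=I_u/I_1$. Let
$$
\theta_k=(|\nabla\psi_k|+\psi_kg/w+\psi_k/\ell_k)/H,
$$
so that $\sum\theta_k\le C$. Define
$$
\kappa_x(A)=\mu_x^1(A)+\mu_x^m(A)+\sum_k\theta_k(x)\,\E\big[(1+|Z_k|/\sqrt n)\,1_{A\cap U_x}(y_k)\big].
$$
Since $L1=1$, we may take $a=0$. Then \eqref{s0} follows from H\"older's inequality. Differentiating the weight, the factor $1-d$ and the Gaussian density, we obtain
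$$
|\nabla I_u|\le H\sum_k\theta_k\Big(\E|u1_{U_x}|(y_k)+\sqrt m\,\big|\E[Z_k(1-d(x,y_k))u(y_k)]\big|\Big).
$$
For a random variable $Y$, the quantity $|\E[Z_kY]|$ is at most $\E[|Z_k||Y|]$. If $p>1$, it is also at most $\gamma_{p'}\|Y\|_p$. Since $m\min(n,p')\le4r$, H\"older's inequality gives $|\nabla I_u|\le Cr^{1/2}H\|u\|_{L_p(\kappa_x)}$. As $I_1\ge c_0$, the quotient rule gives \eqref{s1}.
\end{proof}

\section{Boundary values: the measure $J$ and the linear extension}

Fix $w_0\in\Ac$ which is positive in $\Omega$, vanishes on $\Gamma$, and has $\|w_0\|_X\le1$. A series of bump functions will do. For $0\le\chi\in C_c(\Omega)$ we write
$$
\Ec(F,\chi)=\int\chi\,(|\nabla F|^p+\ve|F|^p)\,dx .
$$
Points of $\Omega\times\Gamma\times\Gamma$ are denoted by $(x,\xi,\eta)$, and $\Delta f=f(\xi)-f(\eta)$.

\begin{lemma}\label{finite}
Let $F_1,\dots,F_N\in\Ac$ and $f_j=F_j|_\Gamma$. There are a measure $\nu$ on $\Omega\times\Gamma\times\Gamma$, functions $\widetilde F_j$ with $|\widetilde F_j|\le\max|f_j|$, and a positive linear operator $T:C(\Gamma)\to W^1_{1,loc}(\Omega)$ with $|Tf|\le\max|f|$, such that for all $j$, $f$ and $\chi$:

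(a) $\widetilde F_j-F_j\in X_0$ and $Tf_j-F_j\in X_0$;

(b) $\Ec(\widetilde F_j,\chi)\le\int\chi|\Delta f_j|^p\,d\nu$ and $\Ec(Tf,\chi)\le r^{p/2}\int\chi|\Delta f|^p\,d\nu$;

(c) $\int w_0^p\,d\nu\le C^p$ and $\int|\Delta f_j|^p\,d\nu\le C^p\|F_j\|_X^p$.
\end{lemma}

\begin{proof}
The construction preserves constants, so we may discard constant $F_j$ and assume $\|F_j\|_X=1$. Let $v=(v_0,\dots,v_N)$ be the vector of the integrals in (c). The requirements other than (c) are preserved by convex combinations of $(\nu,(\widetilde F_j),T)$. So the finite vectors $v$ which they allow form a convex set $\mathcal K\subset[0,\infty)^{N+1}$.

It suffices to find, for each strictly positive probability vector $\lambda$, some $v\in\mathcal K$ with $\langle\lambda,v\rangle\le C^p$. Indeed, suppose that $\mathcal K$ misses $(-\infty,3C^p)^{N+1}$. By separation there is a probability vector $\lambda'$ with $\langle\lambda',v\rangle\ge3C^p$ on $\mathcal K$. The mean of $\lambda'$ and the uniform vector then gives a contradiction.

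Given $\lambda$, put
$$
\Fb=(\lambda_j^{1/p}F_j)_{j=1}^N,\qquad w=\lambda_0^{1/p}w_0+\dist(\Fb,\Fb(\Gamma)),\qquad G=(w,\Fb),
$$
where the distance is taken in $\ell_p$. If $\ve=1$, then $0=\Fb(\dagger)\in\Fb(\Gamma)$, so this distance is at most $\|\Fb\|$. In both cases $w\in\Ac$, $\|w\|_X\le2$ and $\|g\|_{L_p}\le3$. Since $w$ vanishes exactly on $\Gamma$, the mapping $G$ is proper and $w\in X_0$.

Choose a Borel map $\pi:\Omega\to\Gamma$ with $\|\Fb(\pi y)-\Fb(y)\|\le w(y)$. By \eqref{U},
\begin{equation}\label{near}
\|\Fb(\pi y)-\Fb(x)\|\le Cw(x),\qquad y\in U_x .
\end{equation}
Apply Proposition \ref{smooth}. Put $\widetilde F_j=S(f_j\circ\pi)$ and $Tf=L(f\circ\pi)$, and define $\nu$ by
$$
\int\phi\,d\nu=C^p\int_\Omega\int\big[H(x)^p\phi(x,\pi y,\pi x)+\ve\,\phi(x,\pi y,\dagger)\big]\,d\kappa_x(y)\,dx .
$$
Then (b) follows from \eqref{s1} with $a=f(\pi x)$ and \eqref{s0} with $a=0$. By \eqref{near},
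$$
\langle\lambda,v\rangle=\int(\lambda_0w_0^p+\|\Delta\Fb\|^p)\,d\nu
\le C^p\int_\Omega\big[(wH)^p+\ve(w+\|\Fb\|)^p\big]dx\le C^p .
$$
In particular $v$ is finite, so $\widetilde F_j,Tf_j\in X$. Finally, \eqref{near} and \eqref{s0} with $a=F_j(x)$ give
$$
|\widetilde F_j-F_j|+|Tf_j-F_j|\le C\lambda_j^{-1/p}w .
$$
Since $w\in X_0$, Lemma \ref{basic}(ii) gives (a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{main} and Theorem \ref{linear}(i)]
Let $(F_j)$ be dense in $\Ac$ for the norm $\|\cdot\|_*+\max|\cdot|$. Apply Lemma \ref{finite} to its first $N$ terms to get $\nu_N$, $\widetilde F_{j,N}$ and $T_N$. Until the last step we assume $p>1$.

\smallskip
\emph{(Necessity.)} By (c), a subsequence of $\nu_N$ converges vaguely to a Radon measure $\nu$ on $\Omega\times\Gamma\times\Gamma$. Let $J$ be its projection to $\Gamma\times\Gamma$, with the diagonal removed. By (c), $[f_j]_J\le C\|F_j\|_X$. Fatou's lemma extends this to $\Ac$, and Lemma \ref{polar} extends it to $X$. This proves the assertion about polar sets and the right-hand inequality in \eqref{eq}.

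\smallskip
\emph{(The left-hand inequality.)} For fixed $j$ the sequence $\widetilde F_{j,N}$ is bounded in the reflexive space $X$. By (a) and (b), a weak limit point $\widetilde F$ lies in $F_j+X_0$ and satisfies $\Ec(\widetilde F,\chi)\le\int\chi|\Delta f_j|^pd\nu$. Letting $\chi\uparrow1$, we get $\|f_j\|_{\tr X}\le[f_j]_J$. Both $\|\tr F\|_{\tr X}$ and $[\tr F]_J$ are continuous seminorms on $X$, so \eqref{eq} follows.

\smallskip
\emph{(The linear operator.)} If $\Gamma$ is polar, the remaining assertions are trivial. So assume it is not. Then $X_0$ contains no nonzero constant. By the open mapping theorem, $\|\cdot\|_X$ and $\|\cdot\|_*$ are equivalent on $X_0$.

Along a further subsequence, $T_Nf\to Tf$ weak-$*$ in $L_\infty(\Omega)$ for every $f\in C(\Gamma)$. As above, (a) and (b) pass to the limit. The operator $T$ is a positive contraction, so it is given by a kernel of subprobability measures. This extends $T$ to bounded Borel functions. Inequality (b) is preserved under bounded pointwise limits of $f$, because $\chi\,d\nu$ is finite. Therefore
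\begin{equation}\label{T}
\|Tf\|_X\le r^{1/2}[f]_J\qquad\text{for all bounded Borel } f .
\end{equation}

For $F\in\Ac$ put $PF=T(F|_\Gamma)$. By (a), \eqref{T} and density, $PF-F\in X_0$. The equivalence of norms on $X_0$ shows that $P$ extends to a bounded operator on $X$, with
$$
\tr PF=\tr F,\qquad\|PF\|_X\le r^{1/2}[\tr F]_J .
$$
It vanishes on $X_0$. So $\Ext(\tr F)=PF$ is well defined, and Theorem \ref{linear}(i) follows from \eqref{eq}.

\smallskip
\emph{(Sufficiency.)} Let $f$ be quasi-continuous, with associated $h\in\Pc$, and let $[f]_J<\infty$. We may assume that $f$ is Borel.

Suppose first that $|f|\le1$. By \eqref{T}, $Tf\in X$. Given $M$, choose $F\in\Ac$ with $|F|\le1$ and $|f-F|\le1/M$ on $\Gamma\cap\{h\le M\}$. Then $|f-F|\le(1+2h)/M$ on all of $\Gamma$. By positivity, $|Tf-PF|\le(1+2Ph)/M$ a.e.\ in $\Omega$. Taking traces, we get
$$
|\tr Tf-f|\le2(1+2h)/M\quad\text{q.e.}
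$$
Letting $M\to\infty$ gives $f=\tr Tf$.

In general, the truncations $f^M$ of $f$ at $\pm M$ are traces, and $[f-f^M]_J\to0$. So there are constants $a_M$, zero if $\ve=1$, such that $\Ext f^M-a_M$ converges to some $F\in X$. By Lemma \ref{basic}(i), $f^M-a_M\to\tr F$ q.e.\ along a subsequence. Since $\Gamma$ is not polar, $a_M$ converges along it. Hence $f\in\tr X$.

\smallskip
\emph{(The case $p=1$.)} Choose $\chi_i\in C_c^\infty(\Omega)$ with $0\le\chi_i\le1$ such that the sets $\{\chi_i=1\}$ exhaust $\Omega$. We arrange that, together with each term $F$, the sequence $(F_j)$ contains all the functions
\begin{equation}\label{sin}
(1-\chi_i)\,k^{-1}\sin kF,\qquad(1-\chi_i)\,k^{-1}(1-\cos kF),\qquad i,k\ge1 .
\end{equation}
Let $J_N$ be the projection of $\nu_N$ to the complement of the diagonal in $\Gamma\times\Gamma$. The $f_j$ separate points, so by (c) a subsequence of $J_N$ converges vaguely there to a measure $J$. The right-hand inequality in \eqref{eq} follows as before.

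Let $F=F_j$ and $f=f_j$. By (a) and (b), $\|f\|_{\tr X}\le[f]_{J_N}$ for $N\ge j$. The functions \eqref{sin} have norm at most
$$
\tau_{i,k}=\int_{\{\chi_i<1\}}(|\nabla F|+\ve|F|)\,dx+2k^{-1}\|\nabla\chi_i\|_{L_1}.
$$
Where $|\Delta f|\le1/k$, the increment of one of their traces is at least $|\Delta f|/2$ in absolute value. The set $\{|\Delta f|\ge1/k\}$ is compact and misses the diagonal. So (c) gives $\limsup_N[f]_{J_N}\le[f]_J+C\tau_{i,k}$. Letting $k\to\infty$ and then $i\to\infty$, we obtain $\|f\|_{\tr X}\le[f]_J$. Density completes the proof.
\end{proof}

\section{A discrete criterion on the $\alpha$-boundary}

\begin{proof}[Proof of Theorem \ref{discrete}]
Lemma 5.2 and Proposition 3.1 of \cite{S}, together with the maximal theorem, give
$$
\sum_Q(\diam Q)^{n-p}\sup_Q|F-\tr_\alpha F(\omega_Q)|^p\le C(n,p)\|\nabla F\|_{L_p}^p .
$$
Let $\varrho$ be a small multiple of the distance from a fixed point in the metric $ds/\delta$. Its sublevel sets are compact in $\Omega$. If the multiple is small enough, depending on $n$ and $p$, then
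\begin{equation}\label{hardy}
\sum_Q\int_Q|F-\tr_\alpha F(\omega_Q)|^p|\nabla\varrho|^p\,dx\le\|\nabla F\|_{L_p}^p .
\end{equation}

We first compare the two notions of trace. The functionals $F\mapsto\tr_\alpha F(\omega)$ are continuous on $X$, so they vanish on $X_0$. Conversely, if $\tr_\alpha F=0$, then by \eqref{hardy} the compactly supported functions $F\min\{1,(2-\varrho/M)_+\}$ tend to $F$. Thus $\ker\tr_\alpha=X_0$, and the two trace norms coincide. Since $\Ac$ separates points, a sequence representing $\omega\in\DOA$ converges in $\Omega^*$ to a point $\hat\omega\in\Gamma$. We have $F(\hat\omega)=\tr_\alpha F(\omega)$ for $F\in\Ac$.

For $i\ge0$ let $\Gamma_i$ be the finite set of points $\hat\omega_Q$ with $Q\cap\{\varrho\le i+2\}\ne\emptyset$, together with $\dagger$ if $\ve=1$. We claim that in Lemma \ref{finite} the measure $\nu$ can be placed on the closed set
\begin{equation}\label{support}
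\{(x,\xi,\eta):\ \xi,\eta\in\Gamma_{\lfloor\varrho(x)\rfloor+1}\}.
\end{equation}
This condition is convex, so only the construction for a given $\lambda$ has to change.

Let $d_i=\dist(\Fb,\Fb(\Gamma_i))$, attained at a Borel map $\pi_i:\Omega\to\Gamma_i$. Put
$$
\chi_i=(1-|\varrho-i|)_+,\quad\tilde\chi_i=\min\{1,(2-|\varrho-i|)_+\},\quad
w=\lambda_0^{1/p}w_0+\max_i\tilde\chi_id_i .
$$
At points of $Q$ where $\varrho\le i+2$ we have $d_i\le\|\Fb-\Fb(\hat\omega_Q)\|$. Hence \eqref{hardy} gives $\|w\|_X\le3$. The estimate preceding \eqref{hardy} shows that $w\to0$ at $\partial\Omega$. So $w\in X_0$, and $\|w\nabla\varrho\|_{L_p}\le3$ by \eqref{hardy}.

Let $G=(w,\Fb,\tau\log(1+|x|))$. This mapping is proper. Since $p>n$, we have $\|g\|_{L_p}\le5$ for small $\tau>0$. With $S$, $L$, $H$ and $\kappa_x$ built from this $G$, put
$$
\widetilde F_j=\sum_l\chi_lS(f_j\circ\pi_l),\qquad Tf=\sum_l\chi_lL(f\circ\pi_l).
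$$
Writing $i=\lfloor\varrho(x)\rfloor$, define $\int\phi\,d\nu$ to be
$$
C^p\int_\Omega\sum_{l=i}^{i+1}\int\big[(H+|\nabla\varrho|)^p(x)\,\phi(x,\pi_ly,\pi_ix)+\ve\,\phi(x,\pi_ly,\dagger)\big]d\kappa_x(y)\,dx .
$$
Since $\sum\chi_l=1$, property (b) follows from \eqref{s0} and \eqref{s1}. For $l\in\{i,i+1\}$ we have $d_l(x)\le w(x)$, so \eqref{U} gives \eqref{near} with $\pi_l$ in place of $\pi$. The rest of the proof of the lemma is unchanged, and the claim follows.

The limit measure $\nu$ is also carried by \eqref{support}. Hence $J$ is carried by pairs formed from the points $\hat\omega_Q$ and $\dagger$. For $F\in\Ac$, the quantity $[\tr F]_J^p$ is thus a sum $\lambda_1(\tr_\alpha F)$ of the required form. By \eqref{eq}, Fatou's lemma and density,
$$
\|f\|_{\tr X}^p\le\lambda_1(f)\le C^p\|f\|_{\tr X}^p
$$
for every trace $f$ on $\DOA$.

By Shvartsman's theorem, recalled in Section 1.1, $V(f)\le A\|f\|_{\tr X}^p$ with $A=A(n,p)$. Put $\lambda(f)=\lambda_1(f)+V(f)/A$. The norm equivalence persists, with $C+1$ in place of $C$. If $f$ is continuous and $\lambda(f)<\infty$, then $V(f)<\infty$, so $f$ is a trace by the same theorem.
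\end{proof}

\section{A lower bound for linear extension operators}

\begin{proof}[Proof of Theorem \ref{linear}(ii)]
We may assume $n\ge2$. Suppose that every domain in $\R^n$ admits a linear extension operator for $L^1_p$ of norm at most $K$. Then $K\ge1$, and it suffices to show that $K\ge cr^{1/4}$.

\emph{Step 1: a perforated domain.} Let $\Omega$ be the complement of a family of closed balls $B(a,\rho)$. Let $\phi_a:\R^n\to[0,1]$ be Lipschitz functions with non-overlapping supports and with $\phi_a=1$ on $B(a,\rho)$. For $u\in C_c^\infty(\R^n)$, the functions
$$
u'=\sum_au(a)\phi_a,\qquad u''=u+\sum_a(u(a)-u)\phi_a
$$
have the same trace. Let $Ru$ be $\Ext(\tr u')$, continued by $u(a)$ into each ball. Then
$$
Ru-u''\in X_0,\qquad\|\nabla Ru\|_{L_p}\le K\min(\|\nabla u'\|_{L_p},\|\nabla u''\|_{L_p}).
$$

If $p\le n$, we use the critical perforation familiar from homogenization. Let $a$ run over $h\Z^n$. Choose $\rho$ so that the $p$-capacity of $B(a,\rho)$ in $B(a,h/2)$ equals $h^n$, and let $\phi_a$ be the capacitary potential. As $h\to0$,
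$$
\|\nabla u'\|_{L_p}\to\|u\|_{L_p},\quad\|\nabla u''\|_{L_p}\le\|\nabla u\|_{L_p}+o(1),\quad\|u''-u\|_{L_p}\to0 .
$$
For $v\in C_c^\infty(\Omega)$, the mean $v_a$ of $v$ over $\partial B(a,h/2)$ satisfies $h^n|v_a|^p\le\int_{B(a,h/2)}|\nabla v|^p$. The Poincar\'e inequality on the lattice cubes then gives $\|v\|_{L_p}\le(1+C(n,p)h)\|\nabla v\|_{L_p}$.

If $p>n$, let $a$ run over a maximal $1$-separated set. Take $\rho=1/4$ and $\phi_a=\min\{1,(2-4|x-a|)_+\}$. Then
$$
|\nabla u'|\le4\sup|u|,\qquad|\nabla u''|+|u''-u|\le4\sup|\nabla u| .
$$
The balls $B(a,1)$ cover $\R^n$ with multiplicity at most $3^n$. For $v\in C_c^\infty(\Omega)$, integration along their radii gives $\|v\|_{L_p}\le12^{n/p}\|\nabla v\|_{L_p}$.

In both cases, for small $h$, we have $\|Ru-u''\|_{L_p}\le CK\|\nabla u''\|_{L_p}$.

Now let $D=(0,\ell)^n$, and let $\chi$ be a cutoff equal to $1$ on $D$, supported in its $\sqrt\ell$-neighborhood, with $|\nabla\chi|\le2/\sqrt\ell$. Put $Uu=R(\chi u)$. From here on, $\|\cdot\|_q$ and $\langle\cdot,\cdot\rangle$ refer to normalized Lebesgue measure on $D$. Given finitely many nonconstant trigonometric polynomials $u$, take $\ell$ large and then $h$ small. Then
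\begin{equation}\label{UU}
\|\nabla Uu\|_p\le C_1K\|u\|_q,\qquad\|Uu-u\|_p\le C_1K\|\nabla u\|_\infty ,
\end{equation}
where $C_1$ is absolute, $q=p$ if $p<2$, and $q=\infty$ if $p\ge2$.

\emph{Step 2: test functions.} Let $k=\lfloor r\rfloor$ and $u_i=\cos tx_i$ for $i\le k$. The number $t$ is specified below, and we take $\ell$ to be a multiple of $2\pi/t$. For independent random signs $s_i$ put
$$
u=\sum_{i\le k}s_iu_i,\qquad\Psi=\prod_{i\le k}(1+s_iu_i),\qquad\sigma=\sum_{i\le k}\langle Uu_i,u_i\rangle .
$$
Since $\|\Psi\|_1=1$ and $\|\Psi\|_\infty\le2^k$, we have $\|\Psi\|_{\min(p,p')}\le2$. The average of $s_i\Psi$ over the signs is $u_i$. So both $\langle Uu,\Psi\rangle$ and $\langle U\Psi,u\rangle$ have average $\sigma$.

Let $p\ge2$ and $t=4C_1K$. Integration by parts and \eqref{UU} give $\sigma\le kC_1K/t=k/4$. On the other hand, $\langle u,\Psi\rangle=k/2$ and $\|\nabla u\|_\infty\le t\sqrt k$. Hence
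$$
k/4\le k/2-\sigma\le2C_1Kt\sqrt k=8C_1^2K^2\sqrt k .
$$

Let $p<2$ and $t=1/(4C_1K)$. By \eqref{UU}, $\sigma\ge k(1/2-C_1Kt)=k/4$. The function $u$ is the divergence of the field with components $t^{-1}s_i\sin tx_i$, $i\le k$. This field is tangent to $\partial D$ and has length at most $\sqrt k/t$. Hence
$$
k/4\le\sigma\le2C_1K\sqrt k/t=8C_1^2K^2\sqrt k .
$$

In both cases $K\ge ck^{1/4}$, and the theorem is proved.
\end{proof}

\end{document}
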